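\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Blowup for coupled Navier--Stokes systems]{Finite time blowup for coupled Navier--Stokes systems in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely many copies of the three-dimensional Navier--Stokes equations, coupled by a constant symmetric tensor, can blow up from smooth compactly supported data. The coupled system keeps the symmetries, the pointwise energy law and the helicity law of a single copy. We also obtain blowup for a semilinear heat system with a local quadratic nonlinearity and the same scaling and energy law.
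\end{abstract}
\maketitle

\section{Introduction}
We study the formation of singularities for the system
\begin{equation}\label{NS}
u^a_t + \sum_{b,c=1}^m \gamma_{abc}\,(u^b\cdot\nabla)u^c + \nabla p^a = \nu\Delta u^a, \qquad \dv u^a = 0, \qquad 1\le a\le m.
\end{equation}
Here ${\bf u} = (u^1,\dots,u^m)$ is a list of time-dependent vector fields on $\R^3$, the $p^a$ are scalar pressures, and there is no external force. The value of $\nu>0$ is immaterial, since it can be changed by rescaling $t$ and ${\bf u}$. The coupling coefficients are real constants such that
\begin{equation}\label{Symmetry}
\gamma_{abc} \text{ is symmetric in } a,\,b,\,c
\end{equation}
and
\begin{equation}\label{Unit}
\gamma_{1bc} = \delta_{bc}.
\end{equation}
The case $m=1$ is the Navier--Stokes system. Symmetric couplings of many copies go back to Kraichnan's random coupling model of turbulence \cite{Kr}.

For every $m$, the system (\ref{NS}) is invariant under Euclidean motions and under the scaling ${\bf u}\to\lambda{\bf u}(\lambda x,\lambda^2t)$. By (\ref{Unit}) it is also invariant under the Galilean boosts $u^a \to u^a(x-tv,t)+\delta_{a1}v$. By (\ref{Symmetry}), smooth solutions obey the pointwise energy law
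\begin{equation}\label{Energy}
(\partial_t-\nu\Delta)\frac{|{\bf u}|^2}{2} + \dv\Big(\frac12\sum_{a,b,c}\gamma_{abc}(u^a\cdot u^c)\,u^b + \sum_a p^au^a\Big) = -\nu|D{\bf u}|^2.
\end{equation}
The vorticities $\omega^a=\curl u^a$ solve
$$\omega^a_t + \sum_{b,c}\gamma_{abc}\big((u^b\cdot\nabla)\omega^c-(\omega^b\cdot\nabla)u^c\big)=\nu\Delta\omega^a,$$
and the nonlinear term conserves the helicity $\sum_a\int u^a\cdot\omega^a\,dx$.

The theories of Leray \cite{Le} and Caffarelli, Kohn and Nirenberg \cite{CKN} rest on the energy law and on estimates for a nonlinearity that is bilinear in ${\bf u}$ and $D{\bf u}$. Many model equations have been studied in order to decide whether this structure forces regularity. Without the energy law it does not, by work of Montgomery-Smith \cite{MS}, Gallagher and Paicu \cite{GP}, and Li and Sinai \cite{LS}. Scheffer \cite{Sc} produced singular fields that satisfy the local energy inequality, but they solve the equation only with a force adapted to the field. Blowup in the dyadic models of Katz and Pavlovi\'c \cite{KP} and Cheskidov \cite{Ch} was proved for weaker dissipation than that of three-dimensional flow.

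Plech\'a\v{c} and \v{S}ver\'ak proposed two differential models that have both the right scaling and the energy law. The first is the cubic complex Ginzburg--Landau equation \cite{PS1}, for which Dahne and Figueras \cite{DF} have given a computer-assisted construction of self-similar singularities. These come from the focusing Schr\"odinger equation, and the linear part is dispersive. The second \cite{PS2} keeps the heat operator and a first-order quadratic nonlinearity. For this model they found numerical evidence of blowup in dimensions $n\ge5$, and they proved that radial solutions with compactly supported data stay smooth when $n\le4$.

The closest result to ours is due to Tao \cite{T1}. He proved blowup in $\R^3$ for an equation with the Stokes operator as linear part and with a quadratic term that conserves the total energy. That term is an average of the Euler nonlinearity over rotations, dilations and Fourier multipliers, and the proof uses this nonlocal freedom to prescribe which modes interact. As far as we know, it has remained open whether blowup can occur in three dimensions when the energy-conserving quadratic term is a differential expression with constant coefficients, as it is in \cite{PS2} and in the Navier--Stokes equations. We show that it can, even within the class (\ref{NS}).

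\begin{thm}\label{main}
There exist an integer $m$, constants $\gamma_{abc}$ satisfying (\ref{Symmetry}) and (\ref{Unit}), and a smooth solution ${\bf u}$ of (\ref{NS}) on $\R^3\times[-1,0)$ such that:
\begin{enumerate}
\item[(i)] ${\bf u}(\cdot,-1)\in C^\infty_c(\R^3)$, and ${\bf u}\in C([-1,0);H^k(\R^3))$ for every $k$;
\item[(ii)] ${\bf u}$ is unbounded in every neighborhood of $(0,0)$, and for some $C>0$,
$$C^{-1}(-t)^{-1/4}\le\|D{\bf u}(\cdot,t)\|_{L^2}\le C(-t)^{-1/4}.$$
\end{enumerate}
\end{thm}

\begin{rem}
The $\gamma_{abc}$ are the structure constants of a commutative algebra with unit and with an invariant inner product, and (\ref{NS}) is the Navier--Stokes system with values in this algebra. If the algebra is associative, then the multiplication operators are commuting symmetric matrices, and (\ref{NS}) splits into independent Navier--Stokes systems. The complex solutions of \cite{LS} keep associativity and give up positivity of the inner product. Here we keep positivity and do not require associativity.
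\end{rem}

\begin{rem}
Our $m$ is large, and the $\gamma_{abc}$ come from a finite linear system which we prove to be solvable. We make no claim about $m=1$. Three is the lowest possible space dimension, because the classical proof of regularity in the plane works for every $m$.
\end{rem}

The pressure makes (\ref{NS}) nonlocal. Our second result removes this last nonlocal feature. It concerns semilinear parabolic systems
\begin{equation}\label{Local}
{\bf u}_t + B({\bf u},D{\bf u}) = \nu\Delta{\bf u},
\end{equation}
where ${\bf u}=(u^1,\dots,u^m)$ is now unconstrained and $B$ is bilinear with constant coefficients.

\begin{thm}\label{localmain}
There exist $m$, a bilinear map $B$ and a cubic polynomial map $q$ such that
\begin{equation}\label{LocalEnergy}
{\bf v}\cdot B({\bf v},D{\bf v})=\dv q({\bf v}) \quad\text{for all smooth } {\bf v}:\R^3\to\R^{3m},
\end{equation}
and such that (\ref{Local}) has a smooth solution on $\R^3\times[-1,0)$ with the properties (i) and (ii) of Theorem \ref{main}.
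\end{thm}

\begin{rem}
Each component of $B$ is a linear combination of the expressions $(u^b\cdot\nabla)u^c$, $\nabla(u^b\cdot u^c)$ and $(\dv u^b)u^c$. The system is thus rotation invariant, and it is a version with several components of the model in \cite{PS2}.
\end{rem}

Our method comes from Mooney's construction of singular solutions to parabolic systems in the plane \cite{M1}. He first writes down a self-similar map that solves a decoupled system up to an error. He then cancels the error by coupling the components, and adds components so that the coefficients become functions of the solution. We follow this plan. From the sequel \cite{M2} we borrow a spiraling factor, and the device of tuning the diffusion constant so that an integral of the error vanishes. Tao's examples for defocusing systems \cite{T2} are related in spirit. There too the nonlinearity is fitted to a solution with many components, and conservation laws are the essential constraint.

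The new difficulty is that our nonlinearity has to be exactly quadratic. Each component added to correct the error needs an equation of its own, and by (\ref{Symmetry}) it acts back on the others. To close this process we use all at once a basis for a space of fields that are polynomials of degree at most $N$ in similarity variables. The errors have degree about $N$, while products of two fields reach degree $2N$. For large $N$ this leaves enough room to cancel the errors, provided they respect the conservation of energy and helicity.

In Section \ref{Reduction} we reduce both theorems to the construction of a discretely self-similar solution. Section \ref{Blocks} defines the fields and the viscosity and computes the error. In Section \ref{Coupling} we find the coupling and prove Theorem \ref{main}, and in Section \ref{NoPressure} we deduce Theorem \ref{localmain}. Section \ref{Rigidity}, which is independent of the rest, contains a rigidity theorem used in Section \ref{Coupling}. It says that energy and helicity are the only obstructions.

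\section{Reduction}\label{Reduction}
Throughout the paper we write
$$r=(|x|^2-t)^{1/2}.$$
A self-similar solution that decays like $r^{-1}$ has infinite energy, but it is stable up to finitely many directions and can therefore be localized. This principle is well known; compare \cite{JS} and \cite{CRS}. We give the proof in the form we need.

\begin{prop}\label{Localization}
Suppose that (\ref{NS}) or (\ref{Local}) has a smooth solution ${\bf U}\not\equiv0$ on $\R^3\times(-\infty,0)$ such that, for some $\lambda>1$ and all $j,k\ge0$,
\begin{equation}\label{DSS}
{\bf U}(x,t)=\lambda{\bf U}(\lambda x,\lambda^2t),\qquad |\partial_t^jD^k{\bf U}|\le C_{jk}\,r^{-1-2j-k}.
\end{equation}
Then the same system has a smooth solution with the properties (i) and (ii) of Theorem \ref{main}.
\end{prop}

\begin{proof}
Both systems have the form ${\bf u}_t+\Pi B({\bf u},D{\bf u})=\nu\Delta{\bf u}$, where $\Pi$ is either the Leray projection on each field or the identity. Let $\cH$ be the range of $\Pi$ in $\dot H^1(\R^3;\R^{3m})\subset L^6$, with norm $\|v\|=\|Dv\|_{L^2}$. Let $\cH_0$ be the dense subspace $\cH\cap C_c^\infty$. Estimating $B(v,Dw)$ in $L^{3/2}$ gives
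\begin{equation}\label{Bilinear}
\|e^{\nu s\Delta}\Pi B(v,Dw)\|\le Cs^{-3/4}\|v\|\,\|w\|.
\end{equation}
Duhamel's formula therefore yields unique local solutions that are continuous into $\cH$. On compact intervals of existence they depend smoothly on the data. As for the Navier--Stokes equations, a solution with data in $\cH_0$ is smooth and continuous into every $H^k$ for as long as it exists in $\cH$. By (\ref{DSS}), ${\bf U}$ is a solution in $\cH$. By uniqueness and self-similarity, ${\bf U}(\cdot,t)\ne0$ for every $t<0$.

Put ${\bf U}_0={\bf U}(\cdot,-1)$ and $t_1=-\lambda^{-2}$. For $v$ near ${\bf U}_0$ define
$$\cT(v)=\lambda^{-1}{\bf u}(\,\cdot/\lambda,\,t_1),$$
where ${\bf u}$ is the solution with ${\bf u}(\cdot,-1)=v$. Then $\cT$ is smooth and fixes ${\bf U}_0$. Its derivative $T$ at ${\bf U}_0$ sends $v$ to the rescaling of
$$e^{\nu(t_1+1)\Delta}v-\int_{-1}^{t_1}e^{\nu(t_1-s)\Delta}\Pi\big[B({\bf U}(s),Dv(s))+B(v(s),D{\bf U}(s))\big]\,ds,$$
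where $v(s)$ solves the linearized equation with data $v$. The rescaling multiplies norms by $\lambda^{-1/2}$, so the first term contributes an operator of norm at most $\lambda^{-1/2}$.

The second term is compact. To see this, fix $s<t_1$. If ${\bf U}(s)$ is replaced by a test function, the bracket is bounded in $L^2$ by $C\|v(s)\|$ and is supported in a fixed compact set. On such functions $De^{\nu(t_1-s)\Delta}$ is a Hilbert--Schmidt operator. By (\ref{Bilinear}) and density, the integrand is a compact operator applied to $v(s)$. Dominated convergence now shows that the integral maps weakly null sequences to null sequences.

It follows that the spectrum of $T$ in $\{|\zeta|>\lambda^{-1/2}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\theta\in(\lambda^{-1/2},1)$ so that the circle $|\zeta|=\theta$ misses the spectrum. Let $\pi_-$ and $\pi_+$ be the spectral projections for the inside and the outside of this circle. Since $\pi_+$ has finite rank, $\pi_-\cH$ has a finite-dimensional complement $Y\subset\cH_0$.

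Let $\ell_\theta$ be the space of sequences $(w_k)_{k\ge0}$ in $\cH$ with $\sup_k\theta^{-k}\|w_k\|<\infty$. The map
$$\Phi(w,y)=\Big(\big({\bf U}_0+w_{k+1}-\cT({\bf U}_0+w_k)\big)_{k\ge0},\ {\bf U}_0+w_0-y\Big)$$
is $C^1$ from a neighborhood of zero in $\ell_\theta\times Y$ to $\ell_\theta\times\cH$. For $f\in\ell_\theta$, the solutions in $\ell_\theta$ of $w_{k+1}-Tw_k=f_k$ are exactly
$$w_k=T^kg+\sum_{j<k}T^{k-1-j}\pi_-f_j-\sum_{j\ge k}T^{k-1-j}\pi_+f_j,\qquad g\in\pi_-\cH.$$
Since $\cH=\pi_-\cH\oplus Y$, the derivative $D\Phi(0)$ is invertible. Hence we can solve $\Phi(w,y)=(0,v)$ for some $v\in\cH_0$ close to ${\bf U}_0$. Then $v+y\in\cH_0$ and $\cT^k(v+y)={\bf U}_0+w_k\to{\bf U}_0$.

The solution ${\bf u}$ with data $v+y$ thus exists on $[-1,0)$, and
$$\lambda^{-k}{\bf u}(\lambda^{-k}x,\lambda^{-2k}t)\to{\bf U}\quad\text{in } C([-1,t_1];\cH).$$
This gives the rate in (ii). If ${\bf u}$ were bounded near $(0,0)$, the limit would be zero.
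\end{proof}

\section{Building Blocks}\label{Blocks}
In this section we choose ${\bf U}$ and $\nu$. The construction depends on a large integer $L$. From now on $C$ denotes a positive integer, independent of $L$, that may change from line to line.

\subsection{Function spaces}
We work on the open set of points $X=(x,t)$ with $t<|x|^2$. Let
$$z_j=\frac{x_j}{r}\quad(j=1,2,3),\qquad z_4=r^i=e^{i\log r}.$$
The functions $(z_1,z_2,z_3,\log r)$ map this set diffeomorphically onto $\R^4$. For integers $s$ and $N\ge0$, let $E^s_N$ be the complex span of the monomials
$$r^sz_1^{k_1}z_2^{k_2}z_3^{k_3}z_4^{k_4},\qquad 0\le k_1,k_2,k_3\le N,\quad |k_4|\le N.$$
We call $s$ the weight and $N$ the degree. Distinct monomials are linearly independent, and $E^s_N$ is closed under conjugation. A vector or tensor field is said to lie in $E^s_N$ if its entries do.

For $\mu\in\mathbb{C}$ and $z^k=z_1^{k_1}z_2^{k_2}z_3^{k_3}$ we have
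\begin{equation}\label{Derivatives}
\begin{split}
\partial_j(r^\mu z^k)&=r^{\mu-1}\big(k_jz^{k-e_j}+(\mu-|k|)z^{k+e_j}\big),\\
\partial_t(r^\mu z^k)&=\tfrac12(|k|-\mu)\,r^{\mu-2}z^k.
\end{split}
\end{equation}
Thus $\partial_j$ maps $E^s_N$ to $E^{s-1}_{N+1}$, and $\partial_t$ maps it to $E^{s-2}_N$. Since $|z_j|\le1$ for $t<0$, every element of $E^{-1}_N$ satisfies (\ref{DSS}) with $\lambda=e^{2\pi}$.

\subsection{Definition of ${\bf U}$ and $\nu$}
We obtain divergence-free fields from potentials through the operator
$$\cC=\curl\curl=\nabla\dv-\Delta.$$
Let $V$ be the space of real vector fields in $E^1_{3L}$, and let $m=\dim V$. The dilations $A\to\lambda^{-1}A(\lambda x,\lambda^2t)$, $\lambda>0$, and the reflection $A\to A(-x,t)$ generate a compact group $G$ of linear maps of $V$. This group fixes
$$A^1=\frac{t}{r}\,e_1=r(z_1^2+z_2^2+z_3^2-1)\,e_1.$$
Fix a $G$-invariant inner product on $V$. Let $A^2,\dots,A^m$ be an orthonormal basis of the orthogonal complement of $A^1$, multiplied by a small number $\epsilon>0$. Then $A^1,\dots,A^m$ is a basis of $V$ on which $G$ acts by orthogonal matrices. We define
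$$U^a=\cC A^a\in E^{-1}_{3L+2},\qquad {\bf U}=(U^1,\dots,U^m).$$

Consider the convergent integrals
$$I_1(t)=\int_{\R^3}{\bf U}\cdot{\bf U}_t\,dx,\qquad I_2(t)=\int_{\R^3}|D{\bf U}|^2\,dx,\qquad t<0.$$
Because dilations act orthogonally on the basis, both are constant multiples of $(-t)^{-1/2}$. The field $U^1=t\,\cC(r^{-1}e_1)$ is nonzero and exactly self-similar, and it decays like $|x|^{-3}$. Hence $\int|U^1|^2dx$ is a positive multiple of $(-t)^{1/2}$, and the contribution of $U^1$ to $I_1$ is negative. The other fields contribute $O(\epsilon^2)$. We fix $\epsilon$ so small that $I_1<0$, and we set
\begin{equation}\label{Viscosity}
\nu=-I_1/I_2>0.
\end{equation}

\begin{rem}
The dimension enters decisively here. In the plane, the $L^2$ norm of a self-similar field is constant in time, so no energy is released to pay for the dissipation.
\end{rem}

\subsection{The error}
Write $\nabla^s$ for the symmetric part of the spatial gradient. Put
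$$F^a=(\partial_t-\nu\Delta)A^a,\qquad R^a=2\nabla^sF^a-2(\dv F^a)I\in E^{-2}_{3L+3}.$$
The matrices $R^a$ are symmetric and $\dv R^a=-\cC F^a$, so
\begin{equation}\label{Error}
U^a_t+\dv R^a=\nu\Delta U^a.
\end{equation}
The effect of these stresses on energy and helicity is measured by
$$\rho_E=\sum_aR^a:\nabla^sU^a\in E^{-4}_{6L+C},\qquad \rho_H=\sum_aR^a:\nabla^s\curl U^a\in E^{-5}_{6L+C}.$$

\begin{lem}\label{Fluxes}
There are vector fields $\varphi\in E^{-3}_{6L+C}$ and $\psi\in E^{-4}_{6L+C}$ such that $\rho_E=\dv\varphi$ and $\rho_H=\dv\psi$.
\end{lem}

\begin{proof}
Since $G$ acts orthogonally on the basis, $\rho_E$ and $\rho_H$ are homogeneous under all parabolic dilations, so they do not involve $z_4$. For the same reason $\rho_H$ is odd in $x$, so $\int\rho_H\,dx=0$ for $t<0$. Integrating by parts and using (\ref{Error}) and (\ref{Viscosity}), we also get $\int\rho_E\,dx=I_1+\nu I_2=0$.

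Let $s=-4$ or $s=-5$, and use (\ref{Derivatives}) with $\mu=s+1$. The factor $\mu-|k|$ never vanishes. So a monomial $r^sz^k\in E^s_N$ with $k_j\ge1$ is the divergence of a field in $E^{s+1}_N$ plus a multiple of $r^sz^{k-2e_j}$, the latter being absent if $k_j=1$. Repeating this, we write each of $\rho_E,\rho_H$ as a divergence of the required form plus a multiple of $r^s$. The divergence has integral zero, because the field is $O(|x|^{-3})$. The multiple of $r^s$ must therefore vanish.
\end{proof}

\section{Coupling the Fields}\label{Coupling}
For a symmetric matrix field $\Theta$, let
$$(\inc\Theta)_{ij}=\sum_{k,l,k',l'}\varepsilon_{ikl}\,\varepsilon_{jk'l'}\,\partial_k\partial_{k'}\Theta_{ll'}.$$
This is Saint-Venant's operator. It is formally self-adjoint, its values are symmetric and divergence-free, and $\inc\nabla^s=0$. Our goal is the following statement.

\begin{prop}\label{Closure}
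If $L$ is large, there are real constants $\gamma_{abc}$ satisfying (\ref{Symmetry}), real functions $p^a\in E^{-2}_{4L+C}$ and smooth symmetric matrix fields $\Theta^a$ such that
\begin{equation}\label{Stress}
\sum_{b,c}\gamma_{abc}\,U^b\otimes U^c+p^aI+\inc\Theta^a=R^a,\qquad 1\le a\le m.
\end{equation}
In particular, by (\ref{Error}), ${\bf U}$ solves (\ref{NS}).
\end{prop}

To prove it we collect the $m$ equations into one equation for functions of several points $X,Y,Z$ of space-time. Let $K(X,Y,Z)$ take values in $\mathbb{C}^3\otimes\mathbb{C}^3\otimes\mathbb{C}^3$, with one index attached to each point. Let $K^{sym}$ be its average over the six simultaneous permutations of points and indices. Let $P(X,Z)$ take values in $\mathbb{C}^3$, and let $\Theta(X,Z)$ take values in $\text{Sym}_{3\times3}\otimes\mathbb{C}^3$. Define
$$\Psi(K,P,\Theta)(X,Z)=(\cC_X\cC_YK^{sym})(X,X,Z)+I\otimes P(X,Z)+\inc_X\Theta(X,Z).$$
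We will solve
\begin{equation}\label{KernelEquation}
\Psi(K,P,\Theta)=\mathcal{R},\qquad \mathcal{R}(X,Z):=\sum_aR^a(X)\otimes A^a(Z).
\end{equation}
This has the form of the K\'arm\'an--Howarth relation between double and triple correlations \cite{KH}. The essential requirement is that $K$ belong to $V\otimes V\otimes V$, so that no new fields are introduced.

\subsection{Three lemmas on kernels}
Let $F$ be a function of $l$ points, where $l=2$ or $3$. Its $n$-jet $J^nF$ is the list of functions $(\partial^\alpha F)(X,\dots,X)$, $|\alpha|\le n$, where $\partial^\alpha$ runs over the space-time derivatives in all points except the first. Let $[\alpha]$ be the order of $\partial^\alpha$ when time derivatives are counted twice. If $F\in E^{s_1}_{N_1}\otimes\dots\otimes E^{s_l}_{N_l}$, then the entry $\alpha$ of the jet has weight $\sum s_i-[\alpha]$ and degree at most $\sum N_i+|\alpha|$. Conversely, we can prescribe a jet and share its degree among the points as we please.

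\begin{lem}\label{Extension}
Let $s=\sum s_i$ and $N=\sum N_i$. Any list $f_\alpha\in E^{s-[\alpha]}_N$, $|\alpha|\le n$, is the $n$-jet of some
$$F\in E^{s_1}_{N_1+C}\otimes\dots\otimes E^{s_l}_{N_l+C},$$
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Define elements of $E^0_2\otimes E^0_2$ by $\delta_0(X,Z)=-i\big(\overline{z_4(X)}z_4(Z)-1\big)$ and
$$\delta_j=z_j(Z)-z_j(X)+z_j(X)\delta_0\quad(j=1,2,3),\qquad \delta_4=2\sum_{j=1}^3z_j(X)\delta_j-2\delta_0.$$
They vanish for $Z=X$, where their differentials in $Z$ are $dr/r$, $dx_j/r$ and $dt/r^2$ respectively. For $l=2$ let $\delta^\alpha=\delta_1^{\alpha_1}\cdots\delta_4^{\alpha_4}$. For $l=3$ let $\delta^\alpha$ be the corresponding product of the $\delta_j(X,Y)$ and $\delta_j(X,Z)$.

Every monomial in $E^s_N$ is a product of monomials in the spaces $E^{s_i}_{N_i}$. Given $f\in E^{s-[\alpha]}_N$, we can thus find $g\in\bigotimes E^{s_i}_{N_i}$ equal to $r^{[\alpha]}f/\alpha!$ on the diagonal. The $|\alpha|$-jet of $g\,\delta^\alpha$ has the entry $f$ in position $\alpha$ and zeros elsewhere. We now match the entries of order $0,1,\dots,n$ in turn. Each step leaves the lower orders unchanged and raises the degrees by an amount depending only on $n$.
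\end{proof}

\begin{rem}
This lemma is the reason for including $z_4$. The jets of exactly self-similar functions are constrained by Euler's identity.
\end{rem}

\begin{lem}\label{Division}
If $F\in E^s_M\otimes E^{s'}_N$ and $J^{36}F=0$, then
$$F=\sum_{j=1}^4\big(z_j(Z)-z_j(X)\big)^{10}F_j,$$
where $F_j\in E^s_M\otimes E^{s'}_N$ and the exponent of $z_j(Z)$ in $F_j$ is at most $N-10$.
\end{lem}

\begin{proof}
After division by $r(X)^sr(Z)^{s'}z_4(X)^{-M}z_4(Z)^{-N}$, the space $E^s_M\otimes E^{s'}_N$ becomes a space of polynomials in $\xi_j=z_j(X)$ and $\eta_j=z_j(Z)$, with a separate bound on the degree in each variable.

Consider first one pair of variables. The polynomials of degree at most $a$ in $\xi$ and at most $b$ in $\eta$ have a basis
$$(\eta-\xi)^kq_{k,l}(\xi,\eta),\qquad 0\le k\le\min(a,b),\quad 0\le l\le a+b-2k,$$
where $q_{k,l}$ is a monomial of total degree $l$, of degree at most $a-k$ in $\xi$ and at most $b-k$ in $\eta$. Indeed, one subtracts the unique combination of the $q_{0,l}$ with the same values on $\eta=\xi$, divides by $\eta-\xi$, and repeats.

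Expand $F$ in products of four such bases, with coefficients $c_{k,l}$, where now $k$ and $l$ are multi-indices. Choose $k$ with $|k|$ minimal among those that occur. In the Taylor expansion of $F$ about $\eta=\xi$, the coefficient of $(\eta-\xi)^k$ is $\sum_lc_{k,l}\xi^l$. This polynomial does not vanish identically on $\R^3\times S^1$. Since $dz_1,\dots,dz_4$ are linearly independent, $J^{|k|}F\ne0$. Hence $|k|\ge37$, and each term of the expansion has $k_j\ge10$ for some $j$.
\end{proof}

\begin{lem}\label{Products}
For each matrix field $R\in E^{-2}_{2N}$ there is a matrix-valued kernel $W\in E^1_{N+C}\otimes E^1_{N+C}$ such that
$$\big(\cC_X\cC_Y(\phi W)\big)(X,X)=\phi(X,X)R(X)$$
for every smooth scalar function $\phi(X,Y)$. The constant $C$ is absolute.
\end{lem}

\begin{proof}
By linearity we may assume that $R=f\,e_i\otimes e_j$. Choose $l\in\{1,2,3\}$ different from $i$ and $j$. Lemma \ref{Extension} provides $W$ with
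$$W(X,Y)=\frac{(y_l-x_l)^4}{24}\,f(X)\,e_i\otimes e_j+O(|Y-X|^5).$$
The operator $\cC_X\cC_Y$ has order four, so on the diagonal all the derivatives must fall on $(y_l-x_l)^4$. Since $\cC(g(x_l)e_i)=-g''(x_l)e_i$, and likewise for $e_j$, the claim follows.
\end{proof}

\subsection{Solving to high order on the diagonal}
Let $\tau=J^{36}\mathcal{R}$. Its entries have degree at most $6L+C$.

\begin{lem}\label{Diagonal}
There exist
$$K_1\in(E^1_{2L+C})^{\otimes3},\qquad P\in E^{-2}_{4L+C}\otimes E^1_{2L+C},\qquad \Theta\in E^0_{4L+C}\otimes E^1_{2L+C}$$
such that $J^{36}\Psi(K_1,P,\Theta)=\tau$.
\end{lem}

\begin{proof}
{\it Step 1: the equation for the jets.} On the diagonal, a derivative in the first point equals the derivative along the diagonal minus the derivatives in the other points. Hence there is a real matrix $\cM$ of constant-coefficient differential operators on $\R^4$ such that
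$$J^{36}\Psi(K,P,\Theta)=\cM\,(J^{40}K,J^{40}P,J^{40}\Theta)$$
for all smooth $K,P,\Theta$. It does not depend on $L$. Assign to the entry $\alpha$ of the jets of $K,P,\Theta,\Psi$ the weights
\begin{equation}\label{Weights}
3-[\alpha],\qquad -1-[\alpha],\qquad 1-[\alpha],\qquad -1-[\alpha]
\end{equation}
respectively. The entry of $\cM$ that joins an input of weight $s$ to an output of weight $s'$ contains only derivatives $\partial^\beta$ with $[\beta]=s-s'$.

{\it Step 2: the adjoint equation.} Let $d$ be the number of rows of $\cM$. A polynomial map $\sigma:\R^4\to\R^d$ is the list of coefficients of a differential operator $\Sigma$ from vector fields to symmetric matrix fields, determined by
$$\sigma\cdot J^{36}\big(R(X)\otimes A(Z)\big)=R:\Sigma A.$$
Let ${\bf e},{\bf h}\in\R^d$ be the constant lists that correspond to $\nabla^s\cC$ and $\nabla^s\curl\cC$. They are linearly independent, and
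$${\bf e}\cdot\tau=\rho_E,\qquad {\bf h}\cdot\tau=\rho_H.$$

Suppose that $\cM^*\sigma=0$, where $\cM^*$ is the formal adjoint. Then the integral of $\sigma\cdot J^{36}\Psi(K,P,\Theta)$ over $\R^4$ vanishes for all compactly supported $K,P,\Theta$. Take in turn $K=A\otimes A\otimes A$, $P=p\otimes A$ and $\Theta=\Theta_0\otimes A$, with the other two kernels equal to zero. We get
$$\int_{\R^4}\Sigma A:(\cC A\otimes\cC A)=0,\qquad \tr\Sigma A=0,\qquad \inc\Sigma A=0$$
for all $A\in C^\infty_c(\R^4;\R^3)$. By Theorem \ref{RigidityTheorem} below,
\begin{equation}\label{Cokernel}
\sigma=f_1(t)\,{\bf e}+f_2(t)\,{\bf h}
\end{equation}
for some polynomials $f_1,f_2$.

{\it Step 3: duality.} Let $S=\R[\partial_1,\partial_2,\partial_3,\partial_t]$, and let $\mathcal{I}\subset S^d$ be the submodule generated by the columns of $\cM$. Pair $S^d$ with polynomial maps by
$$\langle q,\sigma\rangle=\sum_{i=1}^d\big(q_i(-\partial)\sigma_i\big)(0).$$
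Then $\sigma$ annihilates $\mathcal{I}$ exactly when $\cM^*\sigma=0$. Grade $S^d$ by giving the grade $[\beta]+s'$ to $\partial^\beta$ placed in a row of weight $s'$. By Step 1, $\mathcal{I}$ is a graded subspace. Each graded piece of $S^d$ is finite-dimensional, and each linear functional on it, extended by zero to the other pieces, is given by a polynomial map. Consequently $\mathcal{I}$ contains every $q$ that is annihilated by all maps of the form (\ref{Cokernel}).

Choose ${\bf e}',{\bf h}'\in\R^d$ with ${\bf e}\cdot{\bf e}'={\bf h}\cdot{\bf h}'=1$ and ${\bf e}\cdot{\bf h}'={\bf h}\cdot{\bf e}'=0$. We conclude that $\mathcal{I}$ contains the constant vectors orthogonal to ${\bf e}$ and ${\bf h}$, as well as ${\bf e}'\partial_j$ and ${\bf h}'\partial_j$ for $j=1,2,3$. By Lemma \ref{Fluxes},
$$\tau=(\tau-\rho_E\,{\bf e}'-\rho_H\,{\bf h}')+\sum_{j=1}^3\big({\bf e}'\partial_j\varphi_j+{\bf h}'\partial_j\psi_j\big),$$
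and the first term is pointwise orthogonal to ${\bf e}$ and ${\bf h}$. So $\tau$ is a sum of terms $q(\partial)f$, where $f\in\bigoplus_sE^s_{6L+C}$ and $q$ runs over a finite subset of $\mathcal{I}$ that is independent of $L$. Writing each such $q$ as $\cM q'$, we find $\tau=\cM\kappa$ for a list $\kappa$ with entries in $\bigoplus_sE^s_{6L+C}$.

In each entry of $\kappa$, discard all components except the one of the weight given in (\ref{Weights}). By the homogeneity of $\cM$ we still have $\cM\kappa=\tau$. Finally, Lemma \ref{Extension} realizes $\kappa$ as the jets of kernels $K_1,P,\Theta$ in the stated spaces.
\end{proof}

\begin{rem}
Inverting an underdetermined differential operator by another differential operator is an idea of Gromov \cite[Section 2.3.8]{Gr}. Its value here is that the degree increases only by a constant.
\end{rem}

\subsection{Removing the remaining error}
An error that vanishes to high order on the diagonal can be cancelled with no side effects from the symmetrization.

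\begin{proof}[{\bf Proof of Proposition \ref{Closure}}]
Take $K_1,P,\Theta$ from Lemma \ref{Diagonal}. For $L$ large, the remainder $\mathcal{R}-\Psi(K_1,P,\Theta)$ lies in $E^{-2}_{4L+C}\otimes E^1_{3L}$, and its $36$-jet vanishes. By Lemma \ref{Division} it is a finite sum of terms
\begin{equation}\label{Term}
\big(z_j(Z)-z_j(X)\big)^{10}R(X)\otimes A(Z),
\end{equation}
where $R\in E^{-2}_{4L+C}$ is a symmetric matrix field, and $A\in E^1_{3L}$ is a vector field in which the exponent of $z_j$ is at most $3L-10$.

For such a term let $W\in E^1_{2L+C}\otimes E^1_{2L+C}$ be given by Lemma \ref{Products}, and set
$$K'(X,Y,Z)=3\big(z_j(Z)-z_j(X)\big)^5\big(z_j(Z)-z_j(Y)\big)^5\,W(X,Y)\otimes A(Z).$$
Then $K'\in E^1_{2L+C}\otimes E^1_{2L+C}\otimes E^1_{3L}$. Four of the six permutations of $K'$ contain the factor $(z_j(X)-z_j(Y))^5$. They contribute nothing to $\Psi$, because $\cC_X\cC_Y$ has order four. By Lemma \ref{Products} and the symmetry of $R$, each of the other two contributes one half of (\ref{Term}). So $\Psi(K',0,0)$ equals (\ref{Term}).

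Adding all these kernels to $K_1$, we get a solution $(K,P,\Theta)$ of (\ref{KernelEquation}). Only finitely many constants $C$ have appeared, and we fix $L$ larger than all of them. Then $2L+C\le3L$, so $K\in(E^1_{3L})^{\otimes3}$. After taking real parts we can write
$$K^{sym}=\sum_{a,b,c}\gamma_{abc}\,A^b\otimes A^c\otimes A^a,\qquad P=\sum_ap^a\otimes A^a,\qquad \Theta=\sum_a\Theta^a\otimes A^a,$$
with $\gamma$ real and symmetric. Comparing the coefficients of $A^a(Z)$ in (\ref{KernelEquation}) gives (\ref{Stress}).
\end{proof}

\subsection{Adding a unit}
It remains to arrange (\ref{Unit}). Let $M=\sum_aU^a\otimes U^a$. The rotated fields $QM(Q^Tx,t)Q^T$, $Q\in O(3)$, form a compact subset of a finite-dimensional space. Their average $\overline M$ over $O(3)$ is therefore a finite convex combination of them, say with matrices $Q_k$ and coefficients $\theta_k>0$.

For each $k$, the fields $\sqrt{\theta_k}\,Q_kU^a(Q_k^Tx,t)$ solve (\ref{NS}) with the coupling $\gamma/\sqrt{\theta_k}$. List all these fields as $\tilde U^2,\dots,\tilde U^{\tilde m}$, and let $\tilde\gamma$ be the direct sum of the couplings. Then $\sum_{a\ge2}\tilde U^a\otimes\tilde U^a=\overline M$. Now add the field $\tilde U^1=0$, and extend $\tilde\gamma$ symmetrically by $\tilde\gamma_{1bc}=\delta_{bc}$. The equations with $a\ge2$ do not change, and the first one reads
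$$\dv\overline M+\nabla\tilde p^1=0.$$
The vector field $\dv\overline M$ is smooth and $O(3)$-equivariant. It is thus radial, and hence a gradient, so we can solve for $\tilde p^1$.

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
The coupling $\tilde\gamma$ satisfies (\ref{Symmetry}) and (\ref{Unit}), and $(\tilde U^1,\dots,\tilde U^{\tilde m})$ is a nonzero solution of the corresponding system (\ref{NS}). It satisfies (\ref{DSS}) with $\lambda=e^{2\pi}$. Proposition \ref{Localization} now gives the theorem.
\end{proof}

\begin{rem}
For $m=1$, exactly self-similar solutions with the decay in (\ref{DSS}) are excluded by Tsai \cite{Ts}, who extended the theorem of Ne\v{c}as, R\r{u}\v{z}i\v{c}ka and \v{S}ver\'ak \cite{NRS}. Our solution is discretely self-similar. We do not know whether exact self-similarity is possible for some $m>1$.
\end{rem}

\section{An Example Without Pressure}\label{NoPressure}
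The pressures in Proposition \ref{Closure} have low enough degree to be written as quadratic functions of ${\bf U}$. Indeed, apply Lemma \ref{Products} with $R=\frac13p^aI$ and $\phi=1$. The resulting kernel lies in $E^1_{2L+C}\otimes E^1_{2L+C}$, so for large $L$ its real part belongs to $V\otimes V$. Write this real part as $\sum_{b,c}d_{abc}A^b\otimes A^c$. Taking traces, we obtain
\begin{equation}\label{Pressure}
p^a=\sum_{b,c}d_{abc}\,U^b\cdot U^c.
\end{equation}
We use (\ref{Pressure}) as a constitutive law, and we restore the energy law with terms that vanish on divergence-free fields. Define
$$B^a({\bf u},D{\bf u})=\sum_{b,c}\Big[\gamma_{abc}(u^b\cdot\nabla)u^c+d_{abc}\nabla(u^b\cdot u^c)+\Big(\frac12\gamma_{abc}+d_{bac}\Big)(\dv u^b)\,u^c\Big].$$

\begin{proof}[{\bf Proof of Theorem \ref{localmain}}]
Take the dot product of $B^a$ with $u^a$ and sum over $a$. In the first term use the symmetry of $\gamma$ in $a$ and $c$, and in the second exchange the names of $a$ and $b$. The result is
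$${\bf u}\cdot B({\bf u},D{\bf u})=\dv\sum_{a,b,c}\Big(\frac12\gamma_{abc}+d_{bac}\Big)(u^a\cdot u^c)\,u^b,$$
which is (\ref{LocalEnergy}). By Proposition \ref{Closure}, (\ref{Pressure}) and $\dv U^b=0$, the list ${\bf U}$ solves (\ref{Local}). It satisfies (\ref{DSS}), so Proposition \ref{Localization} applies.
\end{proof}

\section{Rigidity Theorem}\label{Rigidity}
We finish with the result used in Lemma \ref{Diagonal}. It is related to Serre's classification of the first-order invariants of the Euler equations \cite{Se}, but we need to allow any order, time derivatives and variable coefficients. The proof tests the hypothesis on triads of plane waves, a standard tool in turbulence (see e.g. \cite{Wa}).

\begin{thm}\label{RigidityTheorem}
Let $\Sigma$ be a linear differential operator on $\R^4$ with real polynomial coefficients, from vector fields to symmetric $3\times3$ matrix fields. For $A\in C_c^\infty(\R^4;\R^3)$ write $u=\cC A$ and $\omega=\curl u$. Suppose that for all such $A$,
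\begin{equation}\label{Hypothesis}
\int_{\R^4}\Sigma A:(u\otimes u)=0,\qquad \tr\Sigma A=0,\qquad \inc\Sigma A=0.
\end{equation}
Then $\Sigma A=f_1(t)\nabla^su+f_2(t)\nabla^s\omega$ for some polynomials $f_1,f_2$.
\end{thm}

\begin{proof}
{\it Step 1: reduction to constant coefficients.} Recall that $(u\cdot\nabla)u=\omega\times u+\frac12\nabla|u|^2$. So if $w=f_1u+f_2\omega$ with scalar functions $f_1,f_2$, then
\begin{equation}\label{ByParts}
\int\nabla^sw:(u\otimes u)=-\int w\cdot(u\cdot\nabla)u=\frac12\int(\nabla f_1\cdot u+\nabla f_2\cdot\omega)\,|u|^2.
\end{equation}
In particular, the operators in the conclusion satisfy (\ref{Hypothesis}), and we are free to subtract them from $\Sigma$.

We use induction on the degree of the coefficients, starting from $\Sigma=0$. The conditions (\ref{Hypothesis}) are translation invariant, so they are preserved when the coefficients are differentiated in $x_j$ or $t$. By induction, the differentiated operators have the stated form. It follows that, up to an operator with constant coefficients, $\Sigma A$ equals $f_1\nabla^su+f_2\nabla^s\omega$, where all first derivatives of $f_1$ and $f_2$ depend on $t$ alone. Each $f_i$ is then a polynomial in $t$ plus a linear function of $x$. After subtracting the polynomials in $t$ we have
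$$\Sigma A=\nabla^s\big((a\cdot x)u+(b\cdot x)\omega\big)+\Sigma_0A,$$
where $a,b\in\R^3$ and $\Sigma_0$ has constant coefficients. Then $\inc\Sigma_0=0$, and by (\ref{ByParts}),
\begin{equation}\label{Cubic}
\int_{\R^4}\Big(\Sigma_0A:(u\otimes u)+\frac12(a\cdot u+b\cdot\omega)|u|^2\Big)=0.
\end{equation}

{\it Step 2: the symbol.} For $\eta\in\R^4$ with spatial part $\xi$, let $\Sigma_0(\eta)$ be the symbol obtained by replacing $\partial$ with $\eta$. Let $\eta_1+\eta_2+\eta_3=0$ and $A_1,A_2,A_3\in\R^3$, and put $v_j=\xi_j\times(\xi_j\times A_j)$. Polarizing (\ref{Cubic}) and taking Fourier transforms gives
\begin{equation}\label{Triad}
\sum_{cyc}\Big[2\,\Sigma_0(\eta_1)A_1:(v_2\otimes v_3)+\big(a\cdot v_1+b\cdot(\xi_1\times v_1)\big)\,v_2\cdot v_3\Big]=0,
\end{equation}
where the sum is over cyclic permutations of $1,2,3$. (One gets this first for imaginary $\eta_j$, and then for real $\eta_j$ because it is a polynomial identity.) If $\xi_j\ne0$, then $v_j$ can be any vector orthogonal to $\xi_j$, by the choice $A_j=-v_j/|\xi_j|^2$.

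Take $A_1=\xi_1$, so that $v_1=0$. Then $\Sigma_0(\eta_1)\xi_1:(v_2\otimes v_3)=0$. Any linearly independent pair $v_2,v_3$ can occur here, since the equations $v_2\cdot\xi_2=0$ and $v_3\cdot(\xi_1+\xi_2)=0$ have a line of solutions $\xi_2$. Therefore
\begin{equation}\label{Gauge}
\Sigma_0(\eta)\xi=0.
\end{equation}

For $\xi\ne0$, the condition $\inc\Sigma_0=0$ says that the bilinear form $\Sigma_0(\eta)A$ vanishes on $\xi^\perp\times\xi^\perp$. Hence it equals $\frac12(\xi\otimes y+y\otimes\xi)$ for a unique vector $y$. By (\ref{Gauge}), $y$ depends on $A$ only through $v=\xi\times(\xi\times A)$. We write $y=\Lambda(\eta)v$. The linear maps $\Lambda(\eta):\xi^\perp\to\R^3$ depend continuously on $\eta$. With $\Lambda_j=\Lambda(\eta_j)$, the first term in (\ref{Triad}) becomes
$$(\xi_1\cdot v_2)(\Lambda_1v_1\cdot v_3)+(\xi_1\cdot v_3)(\Lambda_1v_1\cdot v_2).$$

{\it Step 3: four polarizations.} Let $\xi_1,\xi_2,\xi_3$ span a plane with unit normal $n$. Put
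$$w_j=n\times\xi_j,\qquad k_j=|\xi_j|^2,\qquad \Omega=n\cdot(\xi_1\times\xi_2)\ne0.$$
With indices taken modulo $3$, we have
$$\xi_{j\pm1}\cdot w_j=\pm\Omega,\qquad \xi_j\times w_j=k_jn,\qquad w_j\cdot(w_{j+1}-w_{j+2})=k_{j+2}-k_{j+1}.$$

The choice $(v_1,v_2,v_3)=(n,n,n)$ in (\ref{Triad}) gives $a\cdot n=0$. As $n$ is arbitrary, $a=0$.

The choice $(n,n,w_3)$ gives
$$\Omega\,(n\cdot\Lambda_1n-n\cdot\Lambda_2n)+k_3\,b\cdot n=0.$$
Letting $\eta_2\to\eta_1$ with $n$ fixed, we find $b\cdot n=0$, so $b=0$. Then $\Sigma_0=\Sigma$ is trace-free, which means that $\Lambda(\eta)$ maps $\xi^\perp$ to itself. The same identity now shows that
$$g(n):=n\cdot\Lambda(\eta)n\qquad(|n|=1,\ \xi\perp n)$$
does not depend on $\eta$. The function $g$ is continuous on the sphere.

The choice $(w_1,w_2,w_3)$ gives, with $g_j=g(w_j/|w_j|)$,
$$g_1(k_3-k_2)+g_2(k_1-k_3)+g_3(k_2-k_1)=0.$$
When $k_2=k_3\ne k_1$ this says that $g_2=g_3$. The pairs of directions of $w_2,w_3$ that arise in this way are dense, so $g$ is constant. Subtracting $g\nabla^su$ from $\Sigma A$, we may assume that $g=0$. Then $\Lambda(\eta)$ is skew-symmetric on $\xi^\perp$, that is, $\Lambda(\eta)v=\mu(\eta)\,\xi\times v$ for a real number $\mu(\eta)$.

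Finally, the choice $(n,w_2,w_3)$ gives, with $\mu_j=\mu(\eta_j)$,
$$(\mu_1-\mu_2)k_2=(\mu_1-\mu_3)k_3.$$
Label the triad so that $\mu_1$ lies between $\mu_2$ and $\mu_3$. Then one side is nonnegative and the other is nonpositive, so $\mu_1=\mu_2=\mu_3$. Thus $\mu(\eta_1)=\mu(\eta_2)$ whenever $\xi_1,\xi_2$ are independent, and $\mu$ is constant. We conclude that $\Sigma A=\mu\nabla^s\omega$.
\end{proof}

\end{document}
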